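\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Campedelli surfaces with $H_1=\Z/6\Z$ or $\Z/7\Z$]{The complex surfaces of general type \\ with $p_g=0$, $K^2=2$ and $H_1=\Z/6\Z$ or $\Z/7\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J29; Secondary 14J10, 13D02}
\keywords{numerical Campedelli surface, moduli space, canonical ring}

\begin{abstract}
We prove that, for $n=6$ and for $n=7$, the minimal complex surfaces of general type with $p_g=0$, $K^2=2$ and $H_1=\Z/n\Z$ form a single irreducible and unirational family with six moduli. Combined with the known results for groups of order $8$ and $9$, this determines the deformation types of all numerical Campedelli surfaces with $|H_1|\ge 6$. The proof uses the paracanonical curves and a self-dual resolution of the canonical ring of the cyclic cover.
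\end{abstract}

\maketitle

\section{Introduction}

A \emph{numerical Campedelli surface} is a minimal complex surface of general type with $p_g=0$ and $K^2=2$. Reid~\cite{Reid} and Xiao~\cite{Xiao} proved that its algebraic fundamental group has order at most $9$. The classification of these surfaces therefore falls into two problems: to find the groups that occur, and to describe all the surfaces with a given group.

For abelian groups the first problem is solved. The last cases were $\Z/6\Z$, realized by Neves--Papadakis~\cite{NP}, and $\Z/4\Z$, realized by H.~Park--J.~Park--Shin~\cite{PPS} and then by Frapporti~\cite{Frapporti}.

The second problem is the analogue for $K^2=2$ of Reid's conjecture that numerical Godeaux surfaces with a given fundamental group form an irreducible family. It was solved for groups of order $9$ by Mendes Lopes--Pardini~\cite{MP} and for groups of order $8$ by Mendes Lopes--Pardini--Reid~\cite{MPR}. For smaller groups we know only of constructions of examples. In particular Reid~\cite{Reid91} obtained surfaces with $\pi_1=\Z/7\Z$ from the Pfaffians of a $7\times7$ matrix, and the surfaces of~\cite{NP} were obtained by unprojection.

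We solve the second problem for the next two abelian groups.

\begin{maintheorem}
Let $n=6$ or $n=7$. The numerical Campedelli surfaces with $H_1=\Z/n\Z$ form one connected component of the moduli space of surfaces of general type. This component is irreducible, unirational and of dimension $6$.
\end{maintheorem}

Thus every such surface is a deformation of the example of Neves--Papadakis or of the example of Reid, and $H_1$ determines its diffeomorphism type. In particular $H_1=\Z/7\Z$ implies that the topological fundamental group is $\Z/7\Z$. We do not compute the topological fundamental group for $n=6$.

We study the canonical model $Y$ of the \'etale cyclic cover of degree $n$. In Section~\ref{s:ring} we show that $|K_Y|$ has no base points and that the canonical image lies on at most one quadric. The canonical ring of $Y$ then has a self-dual resolution of length $n-4$ over the polynomial ring. For $n=7$ this exhibits $Y$ as a Pfaffian surface or as a limit of Pfaffian surfaces; see Section~\ref{s:seven}.

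The case $n=6$ is harder, because the canonical map is not an embedding. Here the key point is that the canonical image misses the coordinate points. This forces enough coefficients of the resolution to be nonzero that its linear part has one of four normal forms. In Section~\ref{s:six} we show that one of them leads to an irreducible parameter space. For the other three we use the multiplication of the canonical ring to bound the number of moduli by $5$, in Sections~\ref{s:six} and~\ref{s:quadric}. This suffices, since every component of the moduli space has dimension at least $6$.

Several of the tools are due to others. The study of the curves in $|K+\tau|$, with $\tau$ a torsion class, follows \cite{Reid, MP, MPR}. Self-dual resolutions of canonical rings, and the rank conditions imposed by the ring structure, were developed by Catanese~\cite{Cat84, Cat97} after Buchsbaum--Eisenbud~\cite{BE}, and in codimension two by Grassi~\cite{Grassi} and B\"ohning~\cite{Bohning}. The degeneration in Section~\ref{s:seven} is modelled on that of Pfaffian Calabi--Yau threefolds of degree $14$ into a quadric, found by G.~Kapustka--M.~Kapustka~\cite{KK}.

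\section{The canonical ring of the cyclic cover}\label{s:ring}

Let $n\in\{6,7\}$. A \emph{marked surface} is the canonical model $X$ of a numerical Campedelli surface with $H_1=\Z/n\Z$, together with a generator $\tau$ of the torsion subgroup of $\operatorname{Pic}X$. By Kuranishi theory, every irreducible component of the moduli space of marked surfaces has dimension at least
\begin{equation}\label{e:six}
10\chi(\mathcal O_X)-2K_X^2=6.
\end{equation}

Let $Y\to X$ be the \'etale cover defined by $\tau$, with Galois group $G$. Since the algebraic fundamental group is finite, $q(Y)=0$. So the canonical ring
\[
R=\bigoplus_{m\ge0,\ k\in\Z/n\Z}R_{m,k},\qquad R_{m,k}=H^0(X,mK_X+k\tau),
\]
of $Y$ is Gorenstein, with $\omega_R=R(1)$. We call $m$ the \emph{degree} and $k$ the \emph{weight}. All modules and matrices below are homogeneous for both gradings. By Riemann--Roch,
\[
\dim R_{1,0}=0,\qquad \dim R_{1,k}=1\ \ (k\ne0),\qquad \dim R_{m,k}=m^2-m+1\ \ (m\ge2).
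\]
For $k\neq 0$ let $x_k$ span $R_{1,k}$ and let $C_k\subset X$ be its divisor. We set $x_0=0$. Let $P=\C[x_1,\dots,x_{n-1}]$, and let $\Sigma\subset\PP^{n-2}$ be the image of the canonical map $\varphi$ of $Y$.

\subsection{Paracanonical curves}

\begin{lemma}\label{l:Z}
For $i\ne j$ the scheme $Z_{ij}=C_i\cap C_j$ has length $2$. An element of $R_{m,k}$ that vanishes on $Z_{ij}$ lies in $(x_i,x_j)$. The restriction of $R_{2,k}$ to $Z_{ij}$ is surjective for $k=i$ and for $k=i+j$.
\end{lemma}

\begin{proof}
On the minimal model write the pull-backs of $C_i$ and $C_j$ as $C+D$ and $C+D'$, where $D$ and $D'$ have no common component. Then $D$ and $D'$ are nonzero and numerically equivalent, so $D^2\ge0$. If $KC>0$, then $KD\le1$, and the index theorem gives $D^2=0$. Then $KD$ is even, hence zero, and so $D=0$. This is absurd.

Therefore $C_i$ and $C_j$ have no common component on $X$. So $x_i,x_j$ is a regular sequence and $(x_i,x_j)$ is saturated. Finally
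\[
\dim (R/(x_i,x_j))_{2,k}=3-\dim R_{1,k-i}-\dim R_{1,k-j}+\dim R_{0,k-i-j},
\]
which equals $2$ for $k=i$ and for $k=i+j$.
\end{proof}

Distinct quadratic monomials of the same weight have no variable in common. By Lemma~\ref{l:Z}, any two of them are linearly independent in $R$. There are at most three in each weight. Hence $\Sigma$ lies on at most one quadric $Q_k$ of weight $k$, and such a quadric has three nonzero terms. For $n=7$ the terms are
\[
Q_0:\ x_1x_6,\ x_2x_5,\ x_3x_4;\qquad Q_{2i}:\ x_i^2,\ x_{3i}x_{6i},\ x_{4i}x_{5i}\quad(i\ne0).
\]
For $n=6$ there are only two monomials in each odd weight, and the possibilities are
\[
Q_0:\ x_3^2,\ x_1x_5,\ x_2x_4;\qquad Q_2:\ x_1^2,\ x_3x_5,\ x_4^2;\qquad Q_4:\ x_5^2,\ x_1x_3,\ x_2^2.
\]
Let $r$ be the number of weights $k$ for which $Q_k$ exists.

\begin{lemma}\label{l:free}
The image $\Sigma$ is a surface, and at least one quadric in the above list does not exist. The system $|K_Y|$ has no base points.
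\end{lemma}

\begin{proof}
By Lemma~\ref{l:Z}, $|K_Y|$ has no fixed curve. If it were composed with a pencil $|F|$, then $2n=(n-2)KF$ on the minimal model of $Y$. This forces $n=6$ and $KF=3$. The index theorem then gives $F^2=0$, which contradicts the adjunction formula.

By Castelnuovo's bound, an irreducible nondegenerate surface in $\PP^N$ lies on at most $\binom{N-1}{2}$ independent quadrics, with equality only for surfaces of minimal degree. For $n=7$ this gives $r\le6$. For $n=6$ and $r=3$ the surface $\Sigma$ would be a cubic scroll or cone. All quadrics through such a surface have rank at most $4$, whereas $Q_0$ has rank $5$.

Suppose that a point $p$ lies on every $C_i$. By Lemma~\ref{l:Z}, each $R_{2,k}$ contains a section that does not vanish at $p$. So the monomials do not span the $3$-dimensional space $R_{2,k}$ for any $k$. Then every quadric in the list exists, a contradiction.
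\end{proof}

\begin{proposition}\label{p:r}
$r\le1$.
\end{proposition}

\begin{proof}
Let $n=7$. Suppose that a quadric has terms $x_ax_{a'}$, $x_bx_{b'}$, $x_cx_{c'}$. Then $x_cx_{c'}$ vanishes on $Z_{ab}$, and by Lemma~\ref{l:Z} neither factor does. So $Z_{ab}$ meets both $C_c$ and $C_{c'}$. If $c=c'$, then $Z_{ab}$ is nonreduced, hence supported at one point.

Assume $r\ge2$. After changing $\tau$ we may assume that $Q_2$ exists, as well as one of $Q_0,Q_4,Q_6,Q_5$. By $Q_2$, the schemes $Z_{34},Z_{35},Z_{46},Z_{56}$ are supported at single points $p_{34},p_{35},p_{46},p_{56}$ of $C_1$.
\begin{itemize}
\item If $Q_0$ exists, then $p_{46}\in C_2\cap C_5$ and $p_{56}\in C_3$. Hence $p_{46}=p_{56}$.
\item If $Q_4$ exists, then each of $Z_{16}$ and $Z_{15}$ is supported at one point of $C_2$. Hence $p_{46}=p_{56}=p_{35}\in C_2$.
\item If $Q_6$ exists, then each of $Z_{14},Z_{45},Z_{25}$ is supported at one point of $C_3$. These give in turn $p_{46}=p_{34}$, $p_{34}=p_{35}$ and $p_{35}\in C_2$.
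\item If $Q_5$ exists, then each of $Z_{34},Z_{13},Z_{24}$ is supported at one point of $C_6$. These give in turn $p_{46}=p_{34}$, $p_{34}=p_{35}$ and $p_{46}\in C_2$.
\end{itemize}
In each case $p_{46}$ lies on all six curves, contrary to Lemma~\ref{l:free}.

Let $n=6$ and assume $r\ge 2$. On $Z_{24}$ two quadrics become $x_a^2=\kappa x_bx_c$ and $x_b^2=\kappa'x_ax_c$, where $\{a,b,c\}=\{1,3,5\}$ and $\kappa\kappa'\neq0$. If $x_a$ and $x_b$ vanish nowhere on $Z_{24}$, then $x_ax_b=\kappa\kappa'x_c^2$ on $Z_{24}$. By Lemma~\ref{l:Z} the third quadric exists, which is impossible.

Otherwise $x_a$ and $x_b$ both vanish at some $p\in Z_{24}$, and $x_c(p)\ne0$ by Lemma~\ref{l:free}. The two quadrics then show that $x_a,x_b\in\mathfrak m_p^2$. So $Z_{ab}$ has length at least $3$, which is also impossible.
\end{proof}

\subsection{A self-dual resolution}

By Lemma~\ref{l:free}, $R$ is a finite Cohen--Macaulay $P$-module. Let $F_\bullet$ be its minimal free resolution, which has length $n-4$. Let $A$ be the matrix of $F_1\to F_0$. Its rows correspond to generators and its columns to relations. The first row corresponds to $1\in R$.

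\begin{proposition}\label{p:res}
The $P$-module $R$ is minimally generated by $1$ and $3n-\binom n2+r$ elements of degree $2$. There are perfect pairings $F_i\times F_{n-4-i}\to D$, where $D$ is free on one generator of degree $n$ and weight $\binom n2$, with the following properties.
\begin{enumerate}
\item If $n=7$, the map $F_2\to F_1$ is skew-symmetric and $F_3\to F_2$ is the transpose of $A$.
\item If $n=6$, the pairing on $F_1$ is alternating, and the rows of $A$ are pairwise orthogonal for the dual form.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the quotient of $R$ by three general linear forms. It is an Artinian Gorenstein ring with Hilbert function $(1,n-4,6,n-4,1)$. A nonzero $x\in B_1$ with $xB_1=0$ would give $n-4>r$ independent quadrics through $\Sigma$. So there is no such $x$. By duality $B_3=B_1B_2$ and $B_4=B_1B_3$, which gives the first assertion.

For the rest we follow~\cite{BE}. Since $\omega_R=R(1)$, we have $\Ext^{n-4}_P(R,D)\cong R$. Represent a generator by a map $F_{n-4}\to D$. Lift the multiplication of $R$ to a chain map $F_\bullet\otimes F_\bullet\to F_\bullet$, and make it graded commutative by averaging. The composite of these two maps defines a chain map from $F_\bullet$ to its shifted dual, which is an isomorphism on homology. Both complexes are minimal, so it is an isomorphism. The symmetry statements follow from graded commutativity.
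\end{proof}

Let $A'$ be the matrix $A$ without its first row, and put
\[
N=\coker A'=R/(P\cdot1).
\]

\begin{lemma}\label{l:rank}
\begin{enumerate}
\item No row of $A$ vanishes at a coordinate point of $\PP^{n-2}$.
\item If the rows of $A'(p)$ are linearly dependent at a point $p\in \PP^{n-2}$, then the first row of $A(p)$ is a linear combination of them.
\item If the support of $N$ in $\PP^{n-2}$ has dimension at most $1$, then $Y$ is the normalization of $\Sigma$. In this case $A$ determines the marked surface.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\coker A(p)$ is the coordinate ring of the fibre $\varphi^{-1}(p)$. Its dimension is less than $n$, because $A$ has at most five rows. If $p$ is a coordinate point, then $G$ acts freely on the fibre, so its length is divisible by $n$. Hence the fibre is empty, which gives (1).

In (2) the ring $\coker A(p)$ is nonzero, so its unit is nonzero. Thus $\dim\coker A(p)=1+\dim\coker A'(p)$, and the two matrices have equal rank. In (3) the finite map $Y\to\Sigma$ is birational, and $\Sigma$ is the support of $\coker A$.
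\end{proof}

\section{Surfaces with $H_1=\Z/7\Z$}\label{s:seven}

Let $n=7$. Consider the skew-symmetric matrices
\begin{equation}\label{e:M}
M=(m_{ij}x_{i+j})_{i,j\in\Z/7\Z},\qquad m_{ij}=-m_{ji}\in\C .
\end{equation}
Since $x_0=0$, they form a vector space of dimension $18$.

\begin{theorem}\label{t:seven}
The map $\varphi$ embeds $Y$ in $\PP^5$. If $r=0$, the ideal of $Y$ is generated by the $6\times6$ Pfaffians of a matrix \eqref{e:M}. If $r=1$, then $Y$ is a flat limit in $\PP^5$ of surfaces defined in this way.
\end{theorem}

\begin{proof}
We have $F_0=P\oplus P(-2)^r$. Since $r\le 1$, the module $F_2$ has no generator of degree at most $3$. By duality $F_1$ has no generator of degree at least $4$. In each weight there are eight cubic monomials, while $\dim R_{3,k}=7$. So $F_1=P(-2)^r\oplus P(-3)^7$, with one cubic relation in each weight.

If $r=0$, then $R$ is a Gorenstein quotient of $P$ of codimension $3$. After relabelling, the middle matrix of its resolution has the form \eqref{e:M}. Its Pfaffians generate the ideal by the Buchsbaum--Eisenbud theorem~\cite{BE}.

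Let $r=1$. The first two maps of the resolution are
\[
A=\begin{pmatrix}Q&f\\0&\ell\end{pmatrix},\qquad
\Psi=\begin{pmatrix}0&v\\-v^t&M_0\end{pmatrix}.
\]
Here $f$, $\ell$, $v$ are rows of seven cubic, linear and quadratic forms, and $M_0$ has the form \eqref{e:M}. The entries of $\ell$ have distinct weights. By Lemma~\ref{l:rank}(1), they are $0,x_1,\dots,x_6$ up to order and nonzero factors. So $N$ has finite length, and $\varphi$ is an embedding.

The equation $A\Psi=0$ gives $\ell M_0=0$ and $\ell v^t=0$. Thus six entries of $v$ form a syzygy of $x_1,\dots,x_6$, which is a combination of Koszul syzygies. The seventh entry lies in $(x_1,\dots,x_6)$. Hence $v=-\ell M_1$ for some matrix $M_1$ of the form \eqref{e:M}. Over $P[\varepsilon]$ put
\[
u=(\varepsilon,\ell),\qquad
\Psi_\varepsilon=\begin{pmatrix}0&v\\-v^t&M_0+\varepsilon M_1\end{pmatrix}.
\]
Then $u\Psi_\varepsilon=0$. Since $\Psi$ has rank $6$, so does $\Psi_\varepsilon$. The $6\times6$ Pfaffians of $\Psi_\varepsilon$ are therefore the coordinates of a $2$-vector $\Pi$ representing its kernel, and $\Pi\wedge u=0$. The entries of $u$ generate an ideal of depth $7$. By exactness of the Koszul complex, $\Pi=w\wedge u$ for a homogeneous polynomial row $w$. It follows that $w\Psi_\varepsilon=0$.

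At $\varepsilon=0$, both $\Pi$ and $(Q,f)\wedge(0,\ell)$ represent the kernel of $\Psi$. They have the same degree, and the coordinates of the latter have no common factor. So they agree up to a nonzero constant. After rescaling $w$ and adding a multiple of $u$, we may assume that $w=(Q,f)$ at $\varepsilon=0$.

Let $A_\varepsilon$ be the matrix with rows $w$ and $u$. The complex formed by $A_\varepsilon$, $\Psi_\varepsilon$, $A_\varepsilon^t$ lifts $F_\bullet$. So $\coker A_\varepsilon$ is flat over $\C[\varepsilon]$ at $\varepsilon=0$. Since $\ell$ vanishes nowhere on $\PP^5$, the associated sheaf is generated by $1$. It is therefore the structure sheaf of a flat family of subschemes of $\PP^5$ with central fibre $Y$.

Write $w=(w_*,(w_i))$. For $\varepsilon\ne0$ we can eliminate the second generator. The ideal of the fibre is then generated by the cubics $\varepsilon w_i-w_*\ell_i$. Up to constants these are the Pfaffians of $M_0+\varepsilon M_1$.
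\end{proof}

\begin{proof}[Proof of the main theorem for $n=7$]
Consider the matrices \eqref{e:M} whose Pfaffians define a surface that has at most rational double points and misses the coordinate points. They form an open subset of $\C^{18}$. The group $G$ acts freely on each such surface, and the quotient is a marked surface. By Theorem~\ref{t:seven}, these quotients are dense in the moduli space of marked surfaces. This space is nonempty by~\cite{Reid91}, so it is irreducible and unirational.

Rescaling the six variables and the seven basis vectors gives an action of a torus of dimension $12$ on these matrices. Its stabilizers are finite, because $Y$ has finitely many automorphisms. So the dimension is at most $18-12$, and it equals $6$ by \eqref{e:six}.
\end{proof}

\section{Surfaces with $H_1=\Z/6\Z$}\label{s:six}

From now on $n=6$. The main theorem follows from the next statement.

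\begin{theorem}\label{t:six}
The moduli space of marked surfaces is irreducible and unirational of dimension $6$.
\end{theorem}

We prove it at the end of this section, using Proposition~\ref{p:quadric} from Section~\ref{s:quadric}. In a family of marked surfaces the matrix $A$ can be chosen algebraically after a stratification and a finite base change. So all the sets whose dimensions we count are constructible.

\subsection{The shape of the presentation}

The generators of degree $2$ are $y_1,y_3,y_5$, together with $y_k$ if $Q_k$ exists. The subscript denotes the weight. The numbers of cubic monomials of weights $0,\dots,5$ are
\begin{equation}\label{e:cubics}
6,\ 6,\ 5,\ 7,\ 5,\ 6.
\end{equation}
Since $\dim R_{3,k}=7$, there are eight cubic relations. We order them so that their weights are $0,0,3,3,1,2,4,5$.

Accordingly we write a row of length $8$ as $v=(v_0,v_3,v_1,v_2,v_4,v_5)$, where $v_0$ and $v_3$ are pairs. The form of Proposition~\ref{p:res} pairs weight $i$ with weight $3-i$. On these rows we may take it to be
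\[
\omega(v,v')=v_0\cdot v_3'-v_3\cdot v_0'+v_1v_2'-v_2v_1'+v_5v_4'-v_4v_5'.
\]
The coefficients of $y_j$ in the cubic relations form a row
\[
\ell_j=(\alpha_jx_{-j},\ \beta_jx_{3-j},\ a_jx_{1-j},\ b_jx_{2-j},\ c_jx_{4-j},\ d_jx_{5-j}),
\]
with $\alpha_j,\beta_j\in\C^2$ and $a_j,b_j,c_j,d_j\in\C$. The coefficient of $x_0$ is ignored. Let $\ell$ be the matrix with rows $\ell_j$, and let $f$ be the row of cubics formed by the coefficients of $1$.

If $r=0$, then $A$ has rows $f,\ell_1,\ell_3,\ell_5$, which are pairwise orthogonal for $\omega$. If $r=1$, there are two more relations, namely $Q=Q_k$ and a dual relation of degree $4$ and weight $3-k$. After splitting off the hyperbolic plane they span, we have
\begin{equation}\label{e:A1}
A=\begin{pmatrix}Q&f&h\\0&\ell&g\end{pmatrix},\qquad \omega(\ell_i,\ell_j)=0,\qquad \omega(\ell_j,f)=Qg_j.
\end{equation}
Here $h$ is a quartic and $g_j$ is a quadric of weight $3-k-j$.

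In both cases the orthogonality of $\ell_1,\ell_3,\ell_5$ reads
\begin{equation}\label{e:iso}
\begin{aligned}
\alpha_3\cdot\beta_1&=-c_1d_3,&\alpha_5\cdot\beta_1&=-b_1a_5,&b_3a_5&=d_3c_5,\\
\alpha_3\cdot\beta_5&=-a_3b_5,&\alpha_1\cdot\beta_5&=-d_1c_5,&b_1a_3&=d_1c_3.
\end{aligned}
\end{equation}
To normalize $\ell$ we may rescale the $x_i$ and the $y_j$. We may also make any homogeneous change of basis of the cubic relations that preserves $\omega$ up to a constant.

\subsection{Surfaces with $r=0$}

Let $r=0$. By Lemma~\ref{l:rank}(1), every variable occurs in every row $\ell_j$. By rescaling we make $b_j=c_j=1$ for all $j$. Then $a_5=d_3$ and $a_3=d_1$, and we make both equal to $1$ by rescaling $x_2$ and $x_4$. The four scalar products in \eqref{e:iso} now equal $-1$. In particular $\beta_1$ and $\beta_5$ are either independent or equal.

If they are independent, we say that the surface is of \emph{main type}. Taking them as a basis, we get
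\begin{equation}\label{e:main}
\ell=\begin{pmatrix}
sx_5&-x_5&x_2&0&0&x_1&x_3&x_4\\
-x_3&-x_3&0&0&x_4&x_5&x_1&x_2\\
-x_1&tx_1&0&x_4&x_2&x_3&x_5&0
\end{pmatrix},\qquad (s,t)\in\C^2.
\end{equation}
If they are equal, we get
\begin{equation}\label{e:special}
\ell=\begin{pmatrix}
-x_5&t_1x_5&x_2&0&0&x_1&x_3&x_4\\
-x_3&t_3x_3&0&0&x_4&x_5&x_1&x_2\\
-x_1&t_5x_1&x_4&0&x_2&x_3&x_5&0
\end{pmatrix}.
\end{equation}

Let $V_\ell$ be the space of rows $f$ with $\omega(\ell_j,f)=0$ for all $j$. By \eqref{e:cubics}, $f$ has $48$ coefficients. The three equations take their values in the $38$-dimensional space of quartics of even weight. The cokernel of this linear system is the component $N_{6,3}$ of $N=\coker\ell$. Hence
\begin{equation}\label{e:V}
\dim V_\ell=10+\dim N_{6,3}.
\end{equation}
Adding quadrics to the $y_j$ changes $f$ by $\sum q_j\ell_j$, where $q_j\in P_{2,j}$. These rows form a subspace $V^0_\ell\subset V_\ell$ of dimension $6$.

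A torus $(\C^*)^2$ acts on $V_\ell/V_\ell^0$ without changing the marked surface. The first factor rescales $f$. The second multiplies $x_2$ and $x_4$ by the same constant and divides the columns of odd weight by it. If $\varphi$ is birational, the stabilizer of the class of $f$ is finite. Indeed, the second component of an element of the stabilizer induces an automorphism of $Y$, and $f\notin V_\ell^0$.

Note that the columns of $\ell$ of odd weight involve only $x_2,x_4$, and the others involve only $x_1,x_3,x_5$. So $N=\bigoplus N^{(m)}$ is also graded by the degree $m$ in $x_2,x_4$. Only $m=0,2,4$ contribute to $N_{6,3}$. Sextics in $x_1,x_3,x_5$ have even weight, so
\begin{equation}\label{e:N0}
N^{(0)}_{6,3}=(R/(x_2,x_4))_{6,3}\cong\C^2.
\end{equation}

\begin{proposition}\label{p:main}
For a surface of main type, $N$ has finite support and $\dim V_\ell/V_\ell^0=6$.
\end{proposition}

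\begin{proof}
The columns of odd weight give the following relations in $N$:
\[
x_2y_1=x_4y_5=x_4y_3+x_2y_5=x_4y_1+x_2y_3=0.
\]
So $N^{(2)}$ is generated by $z=x_2x_4y_3=-x_4^2y_1=-x_2^2y_5$. The other six products of a $y_j$ with a quadratic monomial in $x_2,x_4$ vanish, and $N^{(m)}=0$ for $m\ge3$. Hence $N$ is supported on the finite set $\Sigma\cap\{x_2=x_4=0\}$.

Multiplying the relation $x_1y_1+x_5y_3+x_3y_5=0$ by $x_4^2$, $x_2x_4$ and $x_2^2$ gives $x_1z=x_5z=x_3z=0$. So $N^{(2)}_{6,3}=0$, and we conclude by \eqref{e:V} and \eqref{e:N0}.
\end{proof}

\begin{proposition}\label{p:special}
The marked surfaces with $r=0$ that are not of main type have at most $5$ moduli.
\end{proposition}

\begin{proof}
The three nonzero columns of odd weight in \eqref{e:special} form a circulant matrix. Its cokernel over $\C[x_2,x_4]$ is $\bigoplus_{\rho^3=1}\C[x_2,x_4]/(x_2+\rho x_4)$. The subgroup of order $3$ of $G$ permutes the three summands. For $m\ge2$, forms of degree $m$ separate the three points $x_2+\rho x_4=0$, so $N^{(m)}$ splits accordingly.

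On the summand with $\rho=1$ we have $y_1=y_3=y_5$. There the columns of even weight reduce to the two linear forms
\[
\lambda=x_1+x_3+x_5,\qquad \lambda'=t_1x_5+t_3x_3+t_5x_1.
\]
They are independent, since otherwise $\Sigma$ would contain a plane. So the $t_j$ are not all equal. They matter only up to an affine transformation, and therefore $\ell$ depends on one parameter.

Up to a finite set, the support of $N$ consists of the line $\Lambda=\{x_2+x_4=\lambda=\lambda'=0\}$ and its two translates. For $m=2$ and $m=4$, the part of degree $6$ of $N^{(m)}$ has dimension $3$, with one dimension in each odd weight. So $\dim N_{6,3}=4$ and $\dim V_\ell=14$.

By Lemma~\ref{l:rank}(2), $f(p)$ lies in the row space of $\ell(p)$ for every $p\in\Lambda$. We claim that this imposes at least two linear conditions on $V_\ell$. Let $e=(0,1,0,\dots,0)$. Since the fourth column of $\ell$ is zero, $\psi e\in V_\ell$ for every cubic $\psi$ of weight $0$.

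Let $p\in\Lambda$ with $x_2(p)\ne0$. Up to a factor, the only combination of the rows of $\ell(p)$ that vanishes in the columns of odd weight is their sum, and this sum is zero. So $e$ is not in the row space. Thus $\psi e$ satisfies the condition only if $\psi|_\Lambda=0$. The restrictions of $x_2^3$, $x_2x_5^2$ and $x_4x_1^2$ to $\Lambda$ span a space of dimension $2$, which proves the claim.

By Lemma~\ref{l:rank}(3), the pair $(\ell,f)$ determines the marked surface. The number of moduli is therefore at most $1+(12-6)-2=5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:six}]
Let $U\subset\C^2$ be the locally closed set of those $(s,t)$ for which the matrix \eqref{e:main} has $\dim V_\ell=12$. Let $W\to U$ be the vector bundle of rank $6$ with fibres $V_\ell/V_\ell^0$. By Proposition~\ref{p:main} and Lemma~\ref{l:rank}(3), every surface of main type is determined by a point of $W$. Moreover it arises from a $2$-dimensional orbit of such points.

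The moduli space is nonempty by~\cite{NP}. Let $\mathcal M$ be an irreducible component. By \eqref{e:six} and Propositions~\ref{p:r}, \ref{p:special} and~\ref{p:quadric}, its general member is of main type. So every dense open subset of $\mathcal M$ arises from a constructible subset of $W$ of dimension at least $\dim\mathcal M+2\ge8$.

It follows that $U$ is open in $\C^2$, that this subset is dense in $W$, and that $\dim\mathcal M=6$. Two dense constructible subsets of $W$ meet, so $\mathcal M$ is the only component. It is dominated by the rational variety $W$.
\end{proof}

\section{Canonical images on a quadric}\label{s:quadric}

It remains to prove the following bound.

\begin{proposition}\label{p:quadric}
For $n=6$, the marked surfaces with $r=1$ have at most $5$ moduli.
\end{proposition}

Replacing $\tau$ by $-\tau$ if necessary, we may assume that $Q=Q_k$ with $k=0$ or $k=2$. We use the notation of \eqref{e:A1}. Let $L=\coker\ell$. We regard $g=\sum g_jy_j$ as an element of $L_{4,3-k}$, so that $N=L/Pg$. We shall determine $\ell$, then $g$, and finally $h$.

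\subsection{The linear part}

\begin{lemma}\label{l:normal}
After normalization, $\ell$ and $Q$ are as follows. If $k=0$, the rows correspond to $y_0,y_1,y_3,y_5$, and
\begin{equation}\label{e:k0}
\ell=\begin{pmatrix}
0&0&x_3&0&x_1&x_2&x_4&x_5\\
x_5&tx_5&0&x_2&0&0&x_3&0\\
0&x_3&0&0&x_4&x_5&-x_1&-x_2\\
x_1&0&tx_4&-x_4&0&x_3&0&0
\end{pmatrix}
\end{equation}
with $t=1$, while $Q=x_3^2+x_1x_5-x_2x_4$. If $k=2$, the rows correspond to $y_1,y_2,y_3,y_5$, and
\begin{equation}\label{e:k2}
\ell=\begin{pmatrix}
2x_5&x_5&x_2&0&0&x_1&0&x_4\\
x_4&0&x_1&-x_1&x_5&0&x_2&x_3\\
0&-x_3&0&0&x_4&0&x_1&0\\
-x_1&-x_1&0&x_4&x_2&x_3&-x_5&0
\end{pmatrix},
\end{equation}
while $Q=x_1^2-x_4^2+2x_3x_5$.

Put $q=x_1x_2+x_4x_5$ if $k=0$, and $q=x_2x_3-x_1x_4$ if $k=2$. Then $T=\{Q=q=0\}$ is an integral surface, and $L$ is a Cohen--Macaulay module of rank $1$ on $T$. Outside a finite set, $\ell$ has corank at most $1$.
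\end{lemma}

\begin{proof}
By Lemma~\ref{l:rank}(1), the variable $x_i$ occurs in $\ell_j$ unless $x_i^2$ occurs in $g_j$. The latter requires $2i=3-k-j$.

\emph{The case $k=0$.} The following coefficients are nonzero:
\[
\beta_0,a_0,b_0,c_0,d_0;\qquad \alpha_1,\beta_1,c_1;\qquad a_3,b_3,c_3,d_3;\qquad \alpha_5,\beta_5,b_5.
\]
The equations $\omega(\ell_0,\ell_j)=0$ give $b_1=d_1=a_5=c_5=0$ and
\begin{gather*}
a_0b_3+d_0c_3=b_0a_3+c_0d_3=0,\\
\alpha_1\cdot\beta_0=d_0c_1,\qquad \alpha_3\cdot\beta_0=0,\qquad \alpha_5\cdot\beta_0=a_0b_5.
\end{gather*}
Rescale so that $a_0=b_0=c_0=d_0=c_1=a_3=b_3=b_5=1$. Then $c_3=d_3=-1$. By these equations and \eqref{e:iso}, the vectors $\alpha_5$ and $\alpha_3$ are independent. Taking them as a basis, we obtain \eqref{e:k0} for some $t$. Rescaling $x_3$, and inversely $y_1$ and $y_5$, reduces us to $t\in\{0,1\}$.

Columns $5,8$ show that $q$ annihilates $y_0$ and $y_3$ in $L$. Columns $1,4$ show that it annihilates $y_1$ and $y_5$. The quadric $Q'=x_3^2+t(x_1x_5-x_2x_4)$ also annihilates $L$. For instance
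\[
x_3^2y_0=-tx_4x_3y_5=tx_4(x_2y_0+x_5y_3)=t(x_2x_4-x_1x_5)y_0,
\]
and the other three generators are treated in the same way. For $t=1$ the surface $\{Q'=q=0\}$ is a double cover of a smooth quadric branched along four distinct lines, so it is normal and integral. For $t=0$ it is supported on the quadric $\{x_3=q=0\}$.

\emph{The case $k=2$.} The following coefficients are nonzero:
\[
\alpha_1,\beta_1,b_1,d_1;\qquad \alpha_2,\beta_2,a_2,c_2,d_2;\qquad \alpha_3,a_3,c_3;\qquad a_5,b_5,c_5.
\]
The equations $\omega(\ell_2,\ell_j)=0$ give $c_1=b_3=d_3=0$ and
\begin{gather*}
a_2b_5+d_2c_5=0,\qquad \alpha_2\cdot\beta_5=\alpha_5\cdot\beta_2=0,\\
\alpha_2\cdot\beta_1=c_2d_1,\qquad \alpha_1\cdot\beta_2=a_2b_1,\qquad \alpha_3\cdot\beta_2=d_2c_3.
\end{gather*}
Rescale so that $a_2=c_2=d_2=b_1=d_1=a_3=a_5=b_5=1$. Together with \eqref{e:iso} this gives $c_3=1$ and $c_5=-1$, and shows that $\beta_1$ and $\beta_5$ are independent. In this basis
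\[
\alpha_2=(1,0),\quad \alpha_3=(0,-1),\quad \beta_2=(t,-1),\quad \alpha_5=(-1,-t),\quad \alpha_1=(s,1),
\]
where $st=2$. Rescaling $y_1,y_3$, and inversely $x_1,x_4$, makes $t=1$. This is \eqref{e:k2}.

Put $Q'=x_1^2-x_4^2+2x_3x_5$. The complete intersection $\{Q'=q=0\}$ is the union of an affine plane, where $x_3\ne0$, and the line $x_1=x_3=x_4=0$. So it is integral. Where $x_3\ne0$, columns $2,6,8$ express the other generators through $y_1$, and columns $1,3$ then give $Q'y_1=qy_1=0$. Where $x_3=0$, the matrix $\ell$ has rank $4$ off the above line. On that line it has corank $1$, except at the two points where $x_2^2+x_5^2=0$.

\emph{Both cases.} We have seen that $\ell$ drops rank in codimension at least $2$. By the Buchsbaum--Eisenbud exactness criterion, the self-dual complex
\begin{equation}\label{e:L}
0\to P(-4)^4\to P(-3)^8\xrightarrow{\ \ell\ }P(-2)^4
\end{equation}
defined by $\ell$ and $\omega$ is a resolution of $L$. So $L$ is Cohen--Macaulay of codimension $2$ and multiplicity $4$. Its only associated prime is the radical of $(Q',q)$.

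If $g=0$ in $L$, then $N=L$, and so $\Sigma$ is the support of $L$. This is impossible, because $q$ has only two terms. Thus $g\ne0$. By \eqref{e:A1} we have $Qg=0$ in $L$, so $Q$ belongs to the associated prime. This excludes $t=0$ when $k=0$, and it shows that $Q$ is proportional to $Q'$.

It follows that $L$ has rank $1$ on $T$. The assertion on the corank was checked above for $k=2$. For $k=0$ it holds because $T$ is normal.
\end{proof}

\subsection{The conditions imposed by the ring structure}

\begin{lemma}\label{l:g}
The element $g$ lies in a fixed $4$-dimensional subspace of $L_{4,3-k}$.
\end{lemma}

\begin{proof}
From \eqref{e:L} we find that $\dim L_{4,3-k}$ equals $11-6+1=6$ for $k=0$, and $11-7+1=5$ for $k=2$.

Let $p$ be a smooth point of the quadric $Q=0$ at which $\ell$ has corank $2$ and the row $\ell_i$ vanishes. We claim that $g_i(p)=0$. The rows of $A'(p)$ are dependent. So by Lemma~\ref{l:rank}(2), $f(p)$ is a combination of the $\ell_j(p)$. Differentiating the identities \eqref{e:A1} at $p$ gives
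\[
\omega(d\ell_i,\ell_j(p))=0,\qquad \omega(d\ell_i,f(p))=g_i(p)\,dQ.
\]
The claim follows. Since $\ell_i(p)=0$, the value $g_i(p)$ depends only on the class of $g$ in $L$.

Take a point with $x_1=x_3=x_4=x_2^2+x_5^2=0$. Use $i=5$ if $k=0$, and $i=3$ if $k=2$. The claim says that $x_2^2$ and $x_5^2$ have the same coefficient in $g_i$. If $k=0$, take also a point with $x_2=x_3=x_5=x_1^2+x_4^2=0$, and $i=1$. Then $x_1^2$ and $x_4^2$ have the same coefficient in $g_1$. We obtain two independent conditions for $k=0$ and one for $k=2$.
\end{proof}

\begin{lemma}\label{l:h}
Fix $\ell$, $Q$, $f$ and $g$. Modulo $Q$, the quartics $h$ for which \eqref{e:A1} comes from a marked surface lie in an affine space of dimension at most $3$.
\end{lemma}

\begin{proof}
Let $h$ and $h'$ be two such quartics. We first show that $h-h'$ annihilates $N$.

Both $L$ and $Pg\cong P/(Q,q)$ are Cohen--Macaulay of rank $1$ on $T$. So $N$ is Cohen--Macaulay and is supported on a curve. It therefore suffices to work in the local ring of $P$ at a generic point of this curve. There $\ell$ has corank $1$, and we can use three cubic relations to eliminate three of the $y_j$. We are left with two generators $1$ and $y$. The quartic relation becomes
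\[
(h+\eta)\cdot1+\gamma y=0,
\]
where $\eta$ and $\gamma$ depend only on $\ell$, $f$ and $g$.

Let $\mathfrak c$ be the annihilator of $N$ in this local ring. It contains $\gamma$, and it contains the ideal of $\Sigma$. Its image in $R$ is the conductor of the subring $P\cdot 1$, which is an ideal of $R$. So this image contains $\gamma y$, and hence $h+\eta\in\mathfrak c$. In the same way $h'+\eta\in\mathfrak c$. Thus $h-h'$ annihilates $N$.

Consequently multiplication by $(h-h')/g$ is a homomorphism $L\to P/(Q,q)$ of degree $0$ and weight $0$. It determines $h-h'$ modulo $(Q,q)$. Up to shifts,
\[
\Hom_P(L,P/(Q,q))\cong\Ext^2_P(L,P)\cong L,
\]
where the second isomorphism comes from the self-duality of \eqref{e:L}. The product $Qq$ has degree $4$ and weight $3-k$, while the generator of $D$ has degree $6$ and weight $3$. So the homomorphisms in question correspond to $L_{2,k}=\C y_k$.

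Finally, the part of $(Q,q)/(Q)$ of degree $4$ and weight $3-k$ is $q\cdot(P_{2,k}/\C Q)$, which has dimension $2$. The total is $3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:quadric}]
Fix $\ell$ and $Q$ as in Lemma~\ref{l:normal}. For a row $v$ of linear forms, the substitution
\[
(f,\ g_j,\ h)\mapsto(f+Qv,\ g_j+\omega(\ell_j,v),\ h+\omega(f,v))
\]
is a column operation that preserves \eqref{e:A1}. So by Lemma~\ref{l:g} we may take the column $g$ in a fixed vector space of dimension $4$.

By \eqref{e:A1} and the exactness of \eqref{e:L}, the column $g$ determines $f$ up to a combination of the $\ell_j$ with quadratic coefficients. Such a combination is removed by adding quadrics to the $y_j$. So we may take $f$ to be a fixed linear function of $g$. The quartic $h$ matters only modulo $Q$. By Lemma~\ref{l:h}, the pairs $(g,h)$ that occur form a set of dimension at most $7$. Each pair determines the marked surface, by Lemma~\ref{l:rank}(3).

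A torus $(\C^*)^2$ acts on these pairs without changing the marked surface; we make the choices above equivariantly. The first factor rescales all the $y_j$, and sends $(f,g,h)$ to $(\lambda f,\lambda g,\lambda^2h)$. The second acts on $(x_1,\dots,x_5)$ with exponents $(1,-1,0,1,-1)$ if $k=0$, and $(0,-1,1,0,-1)$ if $k=2$. It preserves $Q$, and it preserves $\ell$ after a rescaling of rows and columns that multiplies $\omega$ by a constant.

The stabilizers are finite, because $g\ne0$ and $Y$ has finitely many automorphisms. Therefore the number of moduli is at most $7-2=5$.
\end{proof}

\end{document}
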